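\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Inequalities for essential skeleta]{Brunn--Minkowski and Alexandrov--Fenchel inequalities for essential skeleta}
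\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Brunn--Minkowski inequality on the essential skeleton of a log canonical Calabi--Yau pair with enough regular functions. We also prove the Alexandrov--Fenchel inequalities for polytopes in the skeleton, on each chamber of a secondary fan. Mirror symmetry predicts these inequalities when the boundary is maximal. Our proof uses the Hodge norm of a family of cyclic covers and needs neither a mirror nor a maximal boundary.

For a degeneration of Calabi--Yau manifolds with any number of parameters, we show that the lattice volume of the skeleton is a Lorentzian polynomial in the direction of degeneration. In the semistable case, the numbers of deepest strata of the various types are therefore log-concave.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

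\subsection{Motivations}
Let $(X,\Delta)$ be a complex log canonical pair with $K_X+\Delta\sim_\Q0$. The quasi-monomial valuations of log discrepancy zero form a cone complex $\Sk(X,\Delta)$, the \emph{essential skeleton} (cf.~\cite{KS,MN}). It has an integral structure, and hence a Lebesgue measure $\vol$. A regular function $f$ on $U=X\setminus\Supp\Delta$ defines ``half-spaces'' $\{v: v(f)\geq-a\}$, so one can speak of polytopes and convex sets in the skeleton. For a toric pair this is ordinary convex geometry in $\R^n$. In general the skeleton has no linear structure, and two of its points cannot be added.

Gross, Hacking and Keel \cite{GHK} conjectured that, for an affine log Calabi--Yau variety with maximal boundary, the integral points of the skeleton index a basis of the coordinate ring of the mirror. Polytopes should then correspond to line bundles on compactifications of the mirror, with matching volumes (cf.~\cite{GHKK}). Likewise, the monodromy cone of a maximal degeneration of compact Calabi--Yau manifolds should be a cone of nef classes on the mirror. Volumes of line bundles satisfy the Brunn--Minkowski inequality \cite{Ok,LM}, and nef classes satisfy the Khovanskii--Teissier inequalities. This leads to a question in which the mirror no longer appears.

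\begin{prob}\label{prob}
Do volumes in essential skeleta satisfy the Brunn--Minkowski and Alexandrov--Fenchel inequalities?
\end{prob}

The wording is ours: it is a numerical prediction of the conjectures above, and we have not seen it posed separately. Suppose that $U$ contains an open torus whose invariant volume form defines $\Delta$. Then the skeleton is $\R^n$, our convex sets are convex in the usual sense, and the classical Brunn--Minkowski inequality applies. This covers cluster varieties and the varieties of \cite{KY1}. The mirror algebras of Gross--Siebert \cite{GS} and Keel--Yu \cite{KY2} offer a route in further cases with maximal boundary, provided that the mirror is irreducible. We know of no earlier result for arbitrary pairs, which may be singular and irrational, with fractional and non-maximal boundary. In this paper we answer {\bf Problem \ref{prob}} in that generality.

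\subsection{Statements of the main results}
Let $X$ be projective and suppose that $\Sk=\Sk(X,\Delta)$ has dimension $d\geq1$. We say that $U$ has \emph{enough functions} if every nontrivial $v\in\Sk$ is negative on some $f\in\cO(U)$. Equivalently, there is a compact polytope around the origin. For nonempty compact sets $A,B\subset\Sk$, put $h_A(f)=\max_{v\in A}(-v(f))$ and
\[
A\boxplus B:=\{v\in\Sk: -v(f)\leq h_A(f)+h_B(f)\ \text{for all}\ 0\neq f\in\cO(U)\}.
\]
In the toric case this is the convex hull of the Minkowski sum.

\begin{thm}[= {\bf Theorem \ref{BM}} + {\bf Corollary \ref{BMsets}}]\label{mainA}
If $U$ has enough functions, then
\[
\vol(A\boxplus B)^{1/d}\geq\vol(A)^{1/d}+\vol(B)^{1/d}.
\]
\end{thm}

Next fix nonzero $f_1,\dots,f_r\in\cO(U)$ such that every nontrivial $v\in\Sk$ is negative on one of them. For $a\in\R^r$ put
\begin{equation}\label{PV}
P(a):=\{v\in\Sk: v(f_i)\geq-a_i\ \text{for all}\ i\},\qquad V(a):=\vol P(a).
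\end{equation}
The hypersurfaces $1+\sum s_if_i=0$ have a discriminant, and the normal fan of its Newton polytope divides $\R^r$ into chambers (cf.~{\bf Definition \ref{chamber}}).

\begin{thm}[= {\bf Theorem \ref{AF}}]\label{mainB}
On the interior of each chamber $C$, the function $V$ agrees with a homogeneous polynomial $V_C$ of degree $d$, possibly zero. Its polarization is nonnegative on $C^d$ and satisfies
\[
V_C(a,b,c_3,\dots,c_d)^2\geq V_C(a,a,c_3,\dots,c_d)\,V_C(b,b,c_3,\dots,c_d)
\]
for all $a,b,c_3,\dots,c_d\in C$.
\end{thm}

Finally, consider an algebraic family of projective Calabi--Yau manifolds which degenerates along $t_1\cdots t_r=0$ with unipotent monodromy. It extends to a Calabi--Yau pair over the base ({\bf Proposition \ref{model}}). The map $\rho(v)=(v(t_1),\dots,v(t_r))$ cuts the skeleton of this pair into compact slices, one for each direction of degeneration.

\begin{thm}[= {\bf Theorem \ref{degen}}]\label{mainC}
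We have $\rho_*\vol=V(y)\,dy$ on $\R^r_{>0}$, where $V$ is a nonzero homogeneous polynomial which is Lorentzian on $\R^r_{\geq0}$.
\end{thm}

(See {\bf Corollary \ref{count}} for the resulting inequalities between numbers of strata.)

The idea behind {\bf Theorems \ref{mainA}} and {\bf \ref{mainB}} is to multiply the Calabi--Yau measure of $(X,\Delta)$ by $|1+\sum s_if_i|^{-2/N}$, with $N$ large. The total mass $I(s)$ becomes finite. As $s$ tends to infinity in the torus along the direction $a$, the leading coefficient of $I(s)$ is $V(a)$. On the other hand, $I(s)$ is a squared Hodge norm on a Hodge bundle of \emph{rank one}. Its leading coefficient therefore obeys the Hodge--Riemann relations of a limiting mixed Hodge structure.

The tools come from earlier work. Cyclic covers with a rank one eigenspace are used in the canonical bundle formula \cite{Ka,Am}. The principle that positivity of direct images is a complex form of the Brunn--Minkowski inequality is Berndtsson's \cite{Be}. The localization of integrals on skeleta is due to Chambert-Loir--Tschinkel \cite{CT} and Boucksom--Jonsson \cite{BJ}. The latter also use Koll\'ar's results on minimal log canonical centers to compare the limit measure with the lattice measure in one-parameter families. At a maximally unipotent point, the analogy between monodromy cones and K\"ahler cones is developed in \cite{CF}.

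\section{Preliminaries}

\subsection{Calabi--Yau pairs and their skeleta}
A \emph{Calabi--Yau pair} is a log canonical (lc) pair $(X,\Delta)$ with $X$ normal and quasi-projective, $\Delta$ an effective $\Q$-divisor, and $K_X+\Delta\sim_\Q0$. Choose an even integer $N$ and a rational $N$-canonical form $\eta$ with divisor $-N\Delta$. The measure $\nu:=|\eta|^{2/N}$ does not change when $\eta$ is replaced by a power.

Let $Y\to X$ be a log resolution. Let $D=\sum D_j$ be a simple normal crossing divisor containing the exceptional locus and the preimage of $\Delta$. Write
\[
\Delta_Y:=-\tfrac1N\dv_Y(\eta)=\sum b_jD_j,\qquad b_j\leq1.
\]
A \emph{stratum} is a connected component $Z$ of $\bigcap_{j\in J}D_j$, where $b_j=1$ for all $j\in J$. It carries a cone $\sigma_Z=\R^J_{\geq0}$ of monomial valuations $v_w$. The union of these cones is $\Sk=\Sk(X,\Delta)$, which is independent of $Y$. We write $|v_w|=\sum w_j$. For a nonzero rational function $f$, the function $v\mapsto v(f)$ is continuous, homogeneous and piecewise linear.

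Put $e=\dim\Sk$. The measure $\vol$ is the sum of the standard Lebesgue measures of the $e$-dimensional cones. It is the asymptotic density of the $\Z$-valued valuations, so it is also independent of $Y$.

We work in the following situation.
\begin{itemize}
\item[$(*)$] There are a projective surjection $\pi:X\to S$ with connected fibers onto a smooth variety, and a point $0\in S$. The image of every lc center contains $0$, and some lc center lies in $\pi^{-1}(0)$.
\end{itemize}
A projective pair with $e\geq1$ satisfies $(*)$ with $S$ a point.

We need the following result of Koll\'ar \cite[Theorem 4.40 and Proposition 4.69]{Ko}. If $(X,\Delta)$ is dlt and satisfies $(*)$, then all minimal lc centers lie in $\pi^{-1}(0)$, and any two are related by a birational map which identifies the Poincar\'e residues of $\eta$.

\begin{lem}\label{residue}
Assume $(*)$, and let $Y$ dominate a dlt modification $X'$ of $(X,\Delta)$. Then $\Sk$ has pure dimension $e$. Every stratum $Z\subset Y$ of codimension $e$ lies over $0$, and the number
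\[
R:=\int_Z|\mathrm{Res}_Z\,\eta|^{2/N}
\]
is positive, finite and independent of $Z$.
\end{lem}

\begin{proof}
The dlt pair on $X'$ has simple normal crossings at the generic point of each lc center. So $\Sk$ is the union of the monomial cones of these centers, and purity follows from Koll\'ar's result.

Take $v\in\sigma_Z$ with $\Q$-linearly independent weights. It has rational rank $e$, so its center $Z'$ on $X'$ is a minimal lc center, and its weights there are also independent. The residue field of $v$ equals both $\C(Z)$ and $\C(Z')$. Its value group is freely generated by either set of weights. Hence $Z\to Z'$ is birational. Moreover, the local equations of the boundary at $Z'$ pull back to units times monomials, with exponent matrix in $GL_e(\Z)$. The residues on $Z$ and $Z'$ therefore agree, and Koll\'ar's result shows that $R$ is independent of $Z$. It is finite because $Z$ is compact and every other $D_j$ which meets $Z$ has $b_j<1$.
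\end{proof}

\subsection{Localization of integrals}
Assume $(*)$ and let $f_1,\dots,f_r$ be nonzero rational functions. Choose $Y$ as in {\bf Lemma \ref{residue}}, with all $\dv(f_i)$ supported on $D$. Put
\[
\rho(v)=(v(f_i))_i,\qquad\Log=(-\log|f_i|)_i:Y\setminus D\to\R^r.
\]
Let $\xi\geq0$ be a continuous function on $Y$ with compact support, equal to $1$ near the fiber over $0$. The next lemma is a variant of the computations in \cite{CT,BJ}.

\begin{lem}\label{local}
Let $\varphi$ and $\varphi_L$, $L\geq1$, be nonnegative Borel functions on $\R^r$. Assume the following.
\begin{itemize}
\item[(a)] For almost every $v\in\Sk$ and every bounded family $u_L\in\R^r$, we have $\varphi_L(L\rho(v)+u_L)\to\varphi(\rho(v))$ as $L\to\infty$.
\item[(b)] For each small $\delta>0$ there are $c,c'>0$ such that
\[
\varphi_L(L\rho(v)+u)\leq c'\exp(-c|v|+\delta|u|)
\]
for all $v\in\Sk$, $u\in\R^r$ and $L\geq1$.
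\end{itemize}
Then, with $\kappa:=(2\pi)^eR$,
\[
\lim_{L\to\infty}L^{-e}\int_Y\xi\cdot(\varphi_L\circ\Log)\,d\nu=\kappa\int_{\Sk}\varphi\circ\rho\ d\vol.
\]
\end{lem}

\begin{proof}
By a partition of unity, $\xi$ is a finite sum of functions $\xi'$, each compactly supported in a unit polydisc with coordinates $z_j$ adapted to $D$. Put $b_j=0$ if $\{z_j=0\}$ is not part of $D$, and let $J=\{j:b_j=1\}$. On the polydisc, $\nu$ is $g\prod|z_j|^{-2b_j}$ times Lebesgue measure, with $g$ smooth and positive.

Write $z_j=\exp(-Lw_j+\ii\theta_j)$ for $j\in J$, and $z_j=\exp(-x_j+\ii\theta_j)$ for $j\notin J$. Each $f_i$ is a monomial times a unit, so $\Log=L\rho(v_w)+u$ with $|u|\leq c_1(1+|x|)$. The contribution of $\xi'$ is
\begin{equation}\label{chart}
L^{|J|}\int\xi'g\ \varphi_L(L\rho(v_w)+u)\,\exp\Big(-2\sum_{j\notin J}(1-b_j)x_j\Big)\,dw\,dx\,d\theta .
\end{equation}
By (b) with $\delta$ small, the integrand has an integrable majorant independent of $L$. The charts with $|J|<e$ thus contribute $o(L^e)$.

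Suppose $|J|=e$, and let $Z$ be the stratum given by $z_j=0$, $j\in J$. For fixed $w\in\R^J_{>0}$, $x$ and $\theta$, the point $z$ converges to a point of $Z$, and $u$ stays bounded. By (a) and dominated convergence, $L^{-e}$ times \eqref{chart} tends to
\[
(2\pi)^e\int_Z\xi'\,|\mathrm{Res}_Z\,\eta|^{2/N}\cdot\int_{\sigma_Z}\varphi\circ\rho\ dw .
\]
Now sum over the charts and apply {\bf Lemma \ref{residue}}.
\end{proof}

\subsection{Limiting mixed Hodge structures}
Let $\D$ be a small disc. Let $H$ be a variation of Hodge structure of weight $n$ over $(\D^*)^k$, given by the primitive cohomology of a smooth projective family. Its polarization $Q$ is normalized so that $\|u\|^2=\ii^{p-q}Q(u,\bar u)$ for $u$ of type $(p,q)$. Assume that the monodromies are unipotent, with logarithms $N_1,\dots,N_k$. Put $N(y)=\sum y_jN_j$ and $t_j=\exp(2\pi\ii z_j)$. We use three standard facts.

\begin{itemize}
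\item[(H1)] The filtration $\exp(-N(z))F^\bullet(z)$ extends holomorphically over $\D^k$, with value $F^\bullet_\infty$ at the origin. This defines the canonical extension of the Hodge bundles. For an algebraic family, algebraic sections are meromorphic in the canonical extension \cite{Sc}.
\item[(H2)] All $N(y)$ with $y\in\R^k_{>0}$ have the same weight filtration $W$, centered at $n$. The pair $(W,F_\infty)$ is a mixed Hodge structure, the $N_j$ have type $(-1,-1)$, and $Q(W_l,W_{l'})=0$ for $l+l'<2n$ \cite{Sc,CK}.
\item[(H3)] Let $y^0,\dots,y^l\in\R^k_{>0}$. If $0\neq u\in\Gr^W_{n+l}$ has type $(p,q)$ and $N(y^0)\cdots N(y^l)u=0$ in $\Gr^W$, then
\[
\ii^{p-q}Q\big(u,N(y^1)\cdots N(y^l)\bar u\big)>0 .
\]
These are the mixed Hodge--Riemann relations of Cattani \cite{Ca}.
\end{itemize}

We allow a finite cyclic group to act on the polarized family, and write a subscript $\chi$ for the eigenspace of a character. If $F^n_\chi$ has rank one and $\Omega$ is a nowhere vanishing holomorphic section of it, then $-\log\|\Omega\|^2$ is plurisubharmonic. This follows from Griffiths' curvature formula \cite{Gr} and holds over any base.

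\subsection{The leading term of a Hodge norm}
\begin{defn}[cf.~\cite{BH,BL}]
A homogeneous polynomial $p$ of degree $d$ is \emph{Lorentzian on a convex cone $C$} if its polarization is nonnegative on $C^d$ and, when $d\geq2$, satisfies the Alexandrov--Fenchel inequality displayed in {\bf Theorem \ref{mainB}}.
\end{defn}

The first half of the next proof is the usual expansion of the Weil--Petersson potential into a polynomial and an exponentially small term, as in \cite{Wa,Le}.

\begin{prop}\label{hodge}
Suppose that $F^n_\chi$ has rank one. Let $\Omega$ be a nowhere vanishing holomorphic section of it over $(\D^*)^k$ which is meromorphic in the canonical extension. Then there are $m\in\Z^k$, $q\geq0$ and a homogeneous polynomial $p$ of degree $q$ such that
\[
\big\|\Omega\big(\exp(-Ly+\ii\theta)\big)\big\|^2=\exp(-2L\langle m,y\rangle)\,L^q\,\big(p(y)+o(1)\big)
\]
as $L\to\infty$, uniformly for $\theta\in\R^k$ and for $y$ in compact subsets of $\R^k_{>0}$. The polynomial $p$ is positive on $\R^k_{>0}$ and Lorentzian on $\R^k_{\geq0}$.
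\end{prop}

\begin{proof}
By (H1) we have $\Omega=t^m\exp(N(z))\,\omega(t)$, where $\omega$ is holomorphic on $\D^k$ and $\omega_0:=\omega(0)$ spans $F^n_{\infty,\chi}$. Since $\operatorname{Im}z=Ly/2\pi$,
\[
|t^m|^{-2}\|\Omega\|^2=\ii^nQ\big(\exp(\ii LN(y)/\pi)\,\omega_0,\bar\omega_0\big)+O(\exp(-cL)).
\]
Let $q$ be minimal with $\omega_0\in W_{n+q}$. The class of $\omega_0$ in $\Gr^W_{n+q}$ has type $(n,q)$. All types in $\Gr^W$ lie in $[0,n]^2$, so $q\geq0$. By (H2), $Q(N(y)^j\omega_0,\bar\omega_0)=0$ for $j>q$. Hence the expansion holds, and $p$ is a positive multiple of the polynomial with polarization
\[
p_0(y^1,\dots,y^q):=\ii^{n-q}Q\big(\omega_0,N(y^1)\cdots N(y^q)\bar\omega_0\big).
\]

From now on we work in $\Gr^W$ and take all arguments in $\R^k_{>0}$. The closed cone follows by continuity. A product of $q+1$ of the operators $N(y)$ sends $\omega_0$ to a class of type $(n-q-1,-1)$, which is zero. So $p_0(y^1,\dots,y^q)>0$ by (H3).

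Let $q\geq2$. Given $x,y,y^3,\dots,y^q$, put $M=N(y^3)\cdots N(y^q)$ and
\[
\lambda=\frac{p_0(x,y,y^3,\dots,y^q)}{p_0(y,y,y^3,\dots,y^q)},\qquad u=N(x-\lambda y)\,\omega_0\in\Gr^W_{n+q-2}.
\]
The $\chi$-eigenspace of type $(n,q)$ is the line $\C\omega_0$, by the rank one hypothesis. Since $N(y)^q:\Gr^W_{n+q}\to\Gr^W_{n-q}$ is an isomorphism, the $\chi$-eigenspace of type $(n-q,0)$ is the line spanned by $N(y)^q\omega_0$. The functional $Q(\cdot,\bar\omega_0)$ is nonzero on this line. The class $N(y)Mu$ lies in it and is killed by that functional, by the choice of $\lambda$. Thus $N(y)Mu=0$. As $u$ has type $(n-1,q-1)$, (H3) gives
\[
0\leq\ii^{n-q}Q(u,M\bar u)=-p_0(x-\lambda y,x-\lambda y,y^3,\dots,y^q).
\]
Expanding the right hand side gives the Alexandrov--Fenchel inequality.
\end{proof}

\section{Convex Geometry on the Skeleton of a Calabi--Yau Pair}

In this section $(X,\Delta)$ is a projective Calabi--Yau pair of dimension $n$, with $d=\dim\Sk\geq1$. We fix nonzero $f_1,\dots,f_r\in\cO(U)$ as in the introduction. By compactness of $\{|v|=1\}$, there is $c_0>0$ such that
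\begin{equation}\label{proper}
\max_i\,(-v(f_i))\geq c_0|v|\qquad\text{for all}\ v\in\Sk.
\end{equation}
The sets $P(a)$ of \eqref{PV} are therefore compact. The function $V$ is homogeneous of degree $d$ and increasing in each variable. By continuity of the measure from above,
\begin{equation}\label{above}
V(a')\to V(a)\quad\text{as}\ a'\to a\ \text{with}\ a'_i\geq a_i\ \text{for all}\ i.
\end{equation}

\subsection{A family of cyclic covers}
Choose a log resolution $Y$ on which $[1:f_1:\dots:f_r]$ is a morphism. Let $G$ be the smallest effective divisor on $Y$ with $\dv(f_i)+G\geq0$ for all $i$. Then $1,f_1,\dots,f_r$ generate $\cO_Y(G)$. Since the $f_i$ are regular on $U$, the divisor $G$ is supported on the preimage of $\Delta$. For $s$ in the torus $T=(\C^*)^r$, put
\[
F_s=1+\sum s_if_i,\qquad\dv(F_s)=H_s-G .
\]

\begin{defn}\label{chamber}
A \emph{discriminant} is a nonzero Laurent polynomial $\Theta=\sum c_\alpha s^\alpha$ such that, whenever $\Theta(s)\neq0$, the divisor $H_s$ is smooth and transverse to all intersections of components of $\Supp\Delta_Y\cup\Supp G$. The \emph{chamber} of a vertex $\alpha_0$ of its Newton polytope is the $r$-dimensional cone
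\[
C=\{a\in\R^r:\langle\alpha-\alpha_0,a\rangle\geq0\ \text{whenever}\ c_\alpha\neq0\}.
\]
\end{defn}

A discriminant exists by Bertini's theorem. We fix one and put $T^\circ=\{\Theta\neq0\}\subset T$.

Replace $\eta$ by a power so that $N\geq4$ and $\Delta_Y-G/N$ has nonnegative coefficient along every divisor which is not exceptional over $X$. This is possible because the non-exceptional components of $G$ are components of $\Delta$. Define
\[
I(s):=\int_Y|F_s|^{-2/N}\,d\nu .
\]

\begin{lem}\label{cover}
There is a smooth projective family over $T^\circ$ of relative dimension $n$, with an action of $\mu_N$, and a character $\chi$ such that $F^n_\chi$ has rank one. This line bundle has a nowhere vanishing algebraic section $\Omega$ with $\|\Omega(s)\|^2=I(s)$.
\end{lem}

\begin{proof}
The $N$-canonical form $\eta/F_s$ has divisor $-NB_s$, where
\[
B_s=\Delta_Y-G/N+H_s/N .
\]
For $s\in T^\circ$, the support of $B_s$ has simple normal crossings. By \eqref{proper}, every component of $\Delta_Y$ with coefficient $1$ occurs in $G$. So all coefficients of $B_s$ are less than $1$, and $I(s)<\infty$.

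Over the complement of $\Supp\Delta_Y\cup\Supp G\cup H_s$, the $N$-th roots of $\eta/F_s$ in the canonical bundle form an \'etale $\mu_N$-cover $W_s$, possibly disconnected. It carries a tautological $n$-form $\Omega(s)$, which is an eigenvector for a faithful character $\chi$. We have $\int_{W_s}|\Omega(s)|^2=NI(s)$.

Normalize $Y\times T^\circ$ in the total space of these covers. The branch divisor has relative simple normal crossings, so the normalization is \'etale locally a product with $T^\circ$. We apply a resolution which is functorial for smooth morphisms \cite{KoR}. The result is an equivariant smooth projective family whose fiber $\overline W_s$ contains $W_s$ as a dense open set. We polarize it by an invariant class. The form $\Omega(s)$ is square integrable, hence holomorphic on $\overline W_s$.

Any holomorphic $n$-form on $\overline W_s$ with character $\chi$ is $h\,\Omega(s)$, where $h$ is a rational function on $Y$ and $\int|h|^2|F_s|^{-2/N}d\nu<\infty$. Along a divisor which is not exceptional over $X$, the coefficient of $B_s$ is nonnegative, so $h$ has no pole there. Since $X$ is normal and projective, $h$ is constant. Thus $F^n_\chi$ has rank one. It remains to rescale $\Omega$ by a constant.
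\end{proof}

\subsection{The volume as a leading coefficient}
Let $d\theta$ be the Haar probability measure on $(\R/2\pi\Z)^r$. For $x\in\R^r$ put
\[
\bar I(x):=\int I\big(\exp(-x+\ii\theta)\big)\,d\theta .
\]

\begin{lem}\label{average}
If all $a_i$ are nonzero, then $L^{-d}\bar I(La)\to\kappa V(a)$ as $L\to\infty$.
\end{lem}

\begin{proof}
For $w\in\R^r_{\geq0}$ put $\Phi(w)=\int|1+\sum w_j\exp(\ii\theta_j)|^{-2/N}d\theta$. Clearly $\Phi(w)\to1$ as $w\to0$. Since $2/N<1$, the mean of $|c+\exp(\ii\theta_1)|^{-2/N}$ over the circle is bounded uniformly in $c\in\C$. Integrating first over the angle of the largest $w_j$, we obtain
\begin{equation}\label{Phi}
\Phi(w)\leq c'\max(1,w_1,\dots,w_r)^{-2/N}.
\end{equation}
By Fubini's theorem, $\bar I(La)=\int\varphi_L\circ\Log\,d\nu$, where
\[
\varphi_L(x)=\Phi\big(\exp(-La_1-x_1),\dots,\exp(-La_r-x_r)\big).
\]

We apply {\bf Lemma \ref{local}} on a higher resolution, with $\xi=1$ and with $\varphi$ the indicator function of $\{x:x_i\geq-a_i\ \text{for all}\ i\}$. Condition (a) holds at every $v$ with $v(f_i)\neq-a_i$ for all $i$. This is almost every $v$, because $a_i\neq0$. For $0<\delta\leq2/N$ and $L\geq1$, the estimates \eqref{proper} and \eqref{Phi} give
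\[
\varphi_L(L\rho(v)+u)\leq c'\exp\big(-\delta(c_0|v|-|a|-|u|)\big).
\]
This is (b).
\end{proof}

\begin{thm}\label{AF}
Let $C$ be a chamber. Either $V$ vanishes on the interior of $C$, or it is positive there and agrees with a homogeneous polynomial $V_C$ of degree $d$ which is Lorentzian on $C$. In the second case, for $a$ in the interior of $C$,
\begin{equation}\label{uniform}
L^{-d}I\big(\exp(-La+\ii\theta)\big)\to\kappa V(a)\quad\text{uniformly in}\ \theta .
\end{equation}
\end{thm}

\begin{proof}
Choose integral generators $u^1,\dots,u^k$ of $C$. Let $\beta:(\C^*)^k\to T$ be the homomorphism given by $s_i=\prod_jt_j^{u^j_i}$. For $\alpha\neq\alpha_0$ with $c_\alpha\neq0$, the pull-back of $s^{\alpha-\alpha_0}$ is a nonconstant monomial with nonnegative exponents. So $\beta$ maps a small punctured polydisc $(\D^*)^k$ into $T^\circ$. Replacing the $u^j$ by multiples, we may assume that the pull-back of the family of {\bf Lemma \ref{cover}} has unipotent monodromy.

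The map $y\mapsto a(y)=\sum y_ju^j$ sends $\R^k_{>0}$ onto the interior of $C$. Also, $\beta$ is surjective on the compact tori. {\bf Proposition \ref{hodge}} therefore gives
\begin{equation}\label{compare}
I\big(\exp(-La(y)+\ii\theta)\big)=\exp(-2L\langle m,y\rangle)\,L^q\,\big(p(y)+o(1)\big)
\end{equation}
uniformly in $\theta$. The same expansion holds for $\bar I(La(y))$.

Suppose that $V$ is positive at some interior point of $C$. By monotonicity it is positive on a nonempty open subset of $C$. Comparing \eqref{compare} with {\bf Lemma \ref{average}}, we find that $\langle m,y\rangle=0$ on a nonempty open set and that $q=d$. Hence $m=0$, and $p(y)=\kappa V(a(y))$ whenever $a(y)$ has nonzero coordinates. By \eqref{above}, this identity holds for all $y\in\R^k_{>0}$.

In particular, $p$ is constant along the kernel of $y\mapsto a(y)$. So $p(y)=\kappa V_C(a(y))$ for a polynomial $V_C$. All assertions now follow from {\bf Proposition \ref{hodge}}.
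\end{proof}

\subsection{Crossing the walls}
To compare different chambers we average $-\log I$ over compact tori, as in the construction of the Ronkin function \cite{PR}.

\begin{thm}\label{BM}
If $P(a)$ and $P(b)$ are nonempty, then
\[
V(a+b)^{1/d}\geq V(a)^{1/d}+V(b)^{1/d}.
\]
\end{thm}

\begin{proof}
By {\bf Lemma \ref{cover}}, $-\log I$ is plurisubharmonic on $T^\circ$. Integration over a small ball on which the $f_i$ are bounded shows that $I$ is locally bounded below on $T$ by a positive constant. So $-\log I$ extends to a plurisubharmonic function on $T$. Its average
\[
\Psi(x):=-\int\log I\big(\exp(-x+\ii\theta)\big)\,d\theta
\]
is then a convex function on $\R^r$. Here we use that $\Theta\neq0$ almost everywhere on each of these tori. Jensen's inequality gives $\log\bar I\geq-\Psi$.

Fix $0<\lambda<1$ and put $c=(1-\lambda)a+\lambda b$. We claim that
\begin{equation}\label{mult}
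V(c)\geq V(a)^{1-\lambda}V(b)^\lambda .
\end{equation}
We may assume that $V(a)$ and $V(b)$ are positive. By \eqref{above} we may increase $a$ and $b$ slightly. So we may also assume that they lie in the interiors of chambers and that $c$ has nonzero coordinates. By \eqref{uniform},
\[
-\Psi(La)=d\log L+\log(\kappa V(a))+o(1),
\]
and similarly for $b$. Therefore
\begin{align*}
\log\bar I(Lc)&\geq-\Psi(Lc)\geq-(1-\lambda)\Psi(La)-\lambda\Psi(Lb)\\
&=d\log L+\log\big(\kappa V(a)^{1-\lambda}V(b)^\lambda\big)+o(1).
\end{align*}
Now \eqref{mult} follows from {\bf Lemma \ref{average}}.

Suppose that $\ell_a=V(a)^{1/d}$ and $\ell_b=V(b)^{1/d}$ are positive. The theorem is then \eqref{mult} applied to $a/\ell_a$ and $b/\ell_b$, with $\lambda=\ell_b/(\ell_a+\ell_b)$. In general, if $P(a)\neq\emptyset$ and $a'_i>a_i$ for all $i$, then $P(a')$ has an interior point. Since $\Sk$ has pure dimension, $V(a')>0$. The same holds for $b$, and we conclude by \eqref{above}.
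\end{proof}

\begin{cor}\label{BMsets}
{\bf Theorem \ref{mainA}} holds.
\end{cor}

\begin{proof}
The skeleton is second countable, so $A\boxplus B$ is cut out by the inequalities attached to a sequence $f_1,f_2,\dots$ in $\cO(U)$. Since $U$ has enough functions, we may arrange that an initial segment satisfies \eqref{proper}. For large $r$, apply {\bf Theorem \ref{BM}} to $f_1,\dots,f_r$ with $a_i=h_A(f_i)$ and $b_i=h_B(f_i)$. We have $A\subset P(a)$ and $B\subset P(b)$. As $r\to\infty$, the compact sets $P(a+b)$ decrease to $A\boxplus B$.
\end{proof}

\subsection{Examples}
\begin{example}
Let $(X,\Delta)$ be toric and let the $f_i$ be characters. Then $P(a)$ is an ordinary polytope with prescribed facet normals. Our chambers play the role of the cones of the secondary fan, which is the normal fan of the Newton polytope of the principal $A$-determinant \cite{GKZ}.
\end{example}

\begin{example}
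Let $X$ be a klt Fano variety. Let $\tau\in H^0(X,-mK_X)$ be a section such that $\Delta=\frac1m\dv(\tau)$ makes $(X,\Delta)$ lc but not klt. Let $\tau_1,\dots,\tau_r\in H^0(X,-mK_X)$ be nonzero sections without common zero, and put $f_i=\tau_i/\tau$. On $\Sk$ we have $v(\tau)=mA_X(v)$, where $A_X$ is the log discrepancy. So $\max_i(-v(f_i))=mA_X(v)$, and \eqref{proper} holds. Hence
\[
a\longmapsto\vol\{v\in\Sk: mA_X(v)-v(\tau_i)\leq a_i\ \text{for all}\ i\}^{1/d}
\]
is concave where it is positive. This applies to every non-klt $\Q$-complement of every klt Fano variety.
\end{example}

\begin{example}
The Calabi--Yau condition cannot be dropped. Take $X=\mathbb{P}^1$, $\Delta=[0]+[1]+[\infty]$ and $f=(z,1/z,1/(z-1))$. The lc valuations form three rays. For $a=(1,1,1)$ and $b=(-2,3,0)$ one finds $V(a)=3$, $V(b)=1$ and $V(a+b)=3$.
\end{example}

\section{Multi-parameter Families of Calabi--Yau Manifolds}

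Let $S$ be a smooth variety with algebraic local coordinates $t_1,\dots,t_r$ at a point $0$. Put $E_i=\{t_i=0\}$, $E=\sum E_i$ and $S^\circ=S\setminus E$. We shrink $S$ around $0$ without further comment. Let $X^\circ\to S^\circ$ be a smooth projective family of connected $n$-folds with trivial canonical bundle. We assume that the monodromy on $H^n$ is unipotent, which can be achieved by extracting roots of the $t_i$.

\subsection{Calabi--Yau models}
\begin{defn}
A \emph{Calabi--Yau model} of the family is a projective extension $\pi:X\to S$, together with a reduced divisor $\Delta$ lying over $E$, such that $(X,\Delta)$ is lc, $K_X+\Delta\sim0$, and some lc center lies in $\pi^{-1}(0)$.
\end{defn}

After shrinking $S$, such a model satisfies $(*)$. Let $\Omega$ be a nowhere vanishing algebraic relative $n$-form on $X^\circ$, and put
\[
\eta=\Omega\wedge d\log t_1\wedge\dots\wedge d\log t_r,\qquad\nu=|\eta|^2 .
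\]
(In the notation of Section 1 we take $N=2$ and the form $\eta^{\otimes2}$.) We use $\Log$ and $\rho$ for the functions $t_1,\dots,t_r$.

Let $\xi$ be the pull-back of a cut-off function supported near $0$. Let $\psi\geq0$ be a nonzero continuous function with compact support in $\R^r_{>0}$. By Fubini's theorem and {\bf Proposition \ref{hodge}},
\begin{equation}\label{fubini}
\int\xi\cdot\psi(\Log/L)\,d\nu\ \sim\ c\,L^{r+q}\int\psi(y)\exp(-2L\langle m,y\rangle)\,p(y)\,dy,
\end{equation}
where $c>0$ is independent of $\psi$.

\begin{prop}\label{model}
A Calabi--Yau model exists.
\end{prop}

\begin{proof}
Let $\Omega$ generate the canonical extension of $F^n$, so that $m=0$ in \eqref{fubini}. Let $Y\to S$ be a projective extension with $Y$ smooth and the preimage of $E$ a simple normal crossing divisor. By (H1), $\|\Omega\|$ has at most logarithmic growth. So $|t_1\cdots t_r|^{\varepsilon}\nu$ is locally finite on $Y$ for every $\varepsilon>0$, and $\eta$ has at most simple poles. Write $\dv(\eta)=M-\Gamma$, where $M\geq0$ and $\Gamma$ is reduced. These divisors lie over $E$ and have no common component.

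On a disc transverse to $E_i$ at a general point, $\|\Omega\|$ is bounded below, by the one-variable case of {\bf Proposition \ref{hodge}}. So $\nu$ has infinite mass over any neighborhood of that point. Hence some component of $\Gamma$ dominates $E_i$. Thus $M$ is \emph{very exceptional}: it is vertical, and every prime divisor of $S$ is the image of a prime divisor not contained in $M$.

We have $K_Y+\Gamma\sim M$. By \cite[Theorem 1.8]{Bi}, a minimal model program with scaling for a $\Q$-factorial dlt pair whose log canonical divisor is equivalent to an effective very exceptional divisor terminates and contracts that divisor. The program does not change $X^\circ$. We obtain a dlt pair $(X,\Delta)$ over $S$ with $\dv(\eta)=-\Delta$.

Suppose that no stratum of $\Gamma$ lies over $0$. Then some coordinate of $\rho$ vanishes identically on each cone. In \eqref{chart}, with $\varphi_L=\psi(\cdot/L)$, the integrand is therefore supported where $|x|\geq c_2L$, for some $c_2>0$ and all large $L$. So the left hand side of \eqref{fubini} decays exponentially, which contradicts $m=0$. Hence $(X,\Delta)$ has an lc center over $0$.
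\end{proof}

\subsection{The volume polynomial of a degeneration}
\begin{thm}\label{degen}
Let $(X,\Delta)$ be a Calabi--Yau model and put $d=\dim\Sk(X,\Delta)-r$. Then $d\geq0$ and
\[
\rho_*\vol=V(y)\,dy\quad\text{on}\ \R^r_{>0},
\]
where $V$ is a homogeneous polynomial of degree $d$. It is positive on $\R^r_{>0}$ and Lorentzian on $\R^r_{\geq0}$.
\end{thm}

\begin{proof}
Choose $\eta$ with divisor $-\Delta$, and let $\Omega$ be the corresponding relative form. Every lc center lies over $E$, so $|\rho(v)|\geq c_0|v|$ on $\Sk$ for some $c_0>0$. Put $\varphi_L=\psi(\cdot/L)$. If $\varphi_L(L\rho(v)+u)\neq0$ and $L\geq1$, then $c_0|v|\leq c_3+|u|$, where $c_3$ depends only on $\psi$. This gives condition (b) of {\bf Lemma \ref{local}}, and (a) holds with $\varphi=\psi$. Together with \eqref{fubini}, we get
\begin{equation}\label{two}
\lim_{L\to\infty}c\,L^{q-d}\int\psi(y)\exp(-2L\langle m,y\rangle)\,p(y)\,dy=\kappa\int\psi\ d(\rho_*\vol).
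\end{equation}

The right hand side is finite for every $\psi$, so all $m_i\geq0$. By {\bf Lemma \ref{residue}}, the strata of maximal codimension lie over $0$, so $\rho$ maps the interiors of their cones into $\R^r_{>0}$. The right hand side is thus positive for some $\psi$. This forces $m=0$, and then $q=d$. Now \eqref{two} says that $V=cp/\kappa$, and {\bf Proposition \ref{hodge}} completes the proof.
\end{proof}

\begin{remark}
For $y\in\Z^r_{>0}$, restrict the family to the arc $t_i=\tau^{y_i}$. By \cite{BJ}, the rescaled measures $|\Omega|^2$ on the fibers converge to a measure on the essential skeleton of this one-parameter degeneration. The proof shows that its total mass is $V(y)$, up to a factor independent of $y$.
\end{remark}

\subsection{An application to semistable families}
Suppose that the model is dlt and semistable at the generic point of each minimal lc center $Z$. This means that every component of $\Delta$ through $Z$ occurs in exactly one $\pi^*E_i$, with multiplicity one. We say that $Z$ has \emph{type} $\alpha\in\Z^r_{\geq0}$ if it lies on $\alpha_i+1$ components of $\pi^*E_i$ for each $i$. Then $\sum\alpha_i=d$. Let $n_\alpha$ be the number of minimal lc centers of type $\alpha$, and let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\Z^r$.

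\begin{cor}\label{count}
The polynomial $\sum_\alpha n_\alpha y^\alpha/\alpha!$ is Lorentzian. In particular, if $\alpha_i,\alpha_j\geq1$, then
\[
n_\alpha^2\geq n_{\alpha+\epsilon_i-\epsilon_j}\,n_{\alpha-\epsilon_i+\epsilon_j}.
\]
\end{cor}

\begin{proof}
The cone of a center of type $\alpha$ is $\prod_i\R_{\geq0}^{\alpha_i+1}$, and $\rho$ adds the coordinates in each factor. The push-forward of its Lebesgue measure has density $y^\alpha/\alpha!$. So the displayed polynomial is $V$. Its polarization takes the value $n_\alpha/d!$ on the tuple in which each $\epsilon_i$ occurs $\alpha_i$ times.
\end{proof}

For example, take a maximal two-parameter degeneration of K3 surfaces with such a model. The slices $\rho^{-1}(y)$ are tiled by $n_{(2,0)}$ triangles of side $y_1$, by $n_{(0,2)}$ triangles of side $y_2$, and by $n_{(1,1)}$ rectangles. The corollary says that there are at least $\sqrt{n_{(2,0)}n_{(0,2)}}$ rectangles.

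\begin{remark}
In the maximal case, mirror symmetry predicts more, namely that $V_C$ and $V$ are volume polynomials of nef classes on projective varieties. We do not prove this. Such polynomials satisfy further inequalities which do not follow from the Hodge--Riemann relations (see \cite{Hu,AHL}), so an additional geometric input would be needed.
\end{remark}

\end{document}
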